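\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\cW{\mathcal{W}}
\def\fb{\mathfrak{b}}

\title{Infinitely many solutions to the Yamabe equation in domains with nontrivial topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Dirichlet problem for the Yamabe equation has infinitely many solutions in every smooth domain of the round $N$-sphere, $N\geq 3$, with nontrivial reduced $\mathbb{Z}_2$-homology. Equivalently, the Bahri--Coron problem has infinitely many solutions under the original hypothesis of Bahri and Coron. The domain need not have symmetries or small holes.

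More precisely, either there are infinitely many positive solutions with bounded energy, or there are sign-changing solutions with arbitrarily large energy. The second alternative holds for an open and dense set of such domains. The sign-changing solutions come from a min-max argument for a system of many point charges.\medskip

\noindent\textsc{Keywords:} Yamabe equation; Bahri--Coron problem; nodal solution; configuration space.\medskip

\noindent\textsc{MSC2020:} 35B33, 35J61, 35J20, 58E05.
\end{abstract}

\section{Introduction and statement of results}

We consider the Dirichlet problem for the Yamabe equation
\begin{equation}\label{eq:sphere}
\begin{cases}
-\Delta_g u+\frac{N(N-2)}{4}u=|u|^{2^*-2}u&\text{in }\mathscr{U},\\
u=0&\text{on }\partial\mathscr{U},
\end{cases}
\end{equation}
where $\mathscr{U}$ is a smooth connected open subset of the round sphere $(\mathbb{S}^N,g)$ with $\overline{\mathscr{U}}\neq\mathbb{S}^N$, $N\geq3$, and $2^*:=\frac{2N}{N-2}$. The energy of a solution is $\frac1N\int|u|^{2^*}$. A stereographic projection turns \eqref{eq:sphere} into the pure critical exponent problem in a bounded domain of $\R^N$, often called the Bahri--Coron problem.

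Solvability depends on the domain. Pohozaev's identity \cite{p} rules out nontrivial solutions in a spherical cap, whereas Bahri and Coron \cite{bc} proved that there is a positive solution whenever
\begin{equation}\label{eq:top}
H_d(\mathscr{U};\mathbb{Z}_2)\neq0\qquad\text{for some }d\geq1.
\end{equation}
We show that the same hypothesis yields infinitely many solutions.

\begin{theorem}\label{thm:main}
If \eqref{eq:top} holds, then problem \eqref{eq:sphere} has infinitely many solutions. More precisely, at least one of the following statements is true.
\begin{itemize}
\item[$(a)$] There are infinitely many positive solutions with uniformly bounded energy.
\item[$(b)$] There is a sequence of sign-changing solutions whose energies tend to infinity and which converges in $L^1(\mathscr{U})$ to a positive solution.
\end{itemize}
\end{theorem}

A solution is called nondegenerate if the linearized Dirichlet problem at it has only the trivial solution. The proof also gives the following result.

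\begin{corollary}\label{cor:main}
\begin{itemize}
\item[$(i)$] If \eqref{eq:sphere} has a nondegenerate positive solution, then $(b)$ holds, whatever the topology of $\mathscr{U}$.
\item[$(ii)$] Among the domains that satisfy \eqref{eq:top}, statement $(b)$ holds for a set which is open and dense with respect to smooth deformations.
\end{itemize}
\end{corollary}

We do not know whether $(b)$ also holds in every domain where $(a)$ occurs.

Infinitely many solutions are easy to obtain when $\mathscr{U}$ is invariant under a group of isometries without finite orbits, since the problem is then compact in the space of invariant functions. The annulus is the first example \cite{kw}. This compactness underlies the work of Clapp, Salda\~na and Szulkin \cite{css}, which is our starting point. They use $[O(m)\times O(n)]$-invariant solutions to \eqref{eq:sphere} to build optimal partitions of $\mathbb{S}^N$ and nodal solutions on the whole sphere. The cells of their partitions are diffeomorphic to $\mathbb{S}^{m-1}\times\mathbb{B}^n$, $\mathbb{S}^{m-1}\times\mathbb{S}^{n-1}\times(0,1)$ or $\mathbb{B}^m\times\mathbb{S}^{n-1}$. By Theorem \ref{thm:main}, every domain of one of these topological types carries infinitely many solutions, however far it is from being symmetric.

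In the absence of such compactness, the multiplicity results that we know of give finitely many solutions in special domains. For a domain with a small hole, Coron \cite{co} found a positive solution, Clapp and Weth \cite{cw} found a second solution, and Ge, Musso and Pistoia \cite{gmp} showed that the number of sign-changing solutions tends to infinity as the hole shrinks. Domains with a large finite group of symmetries are treated in \cite{cp,cf}. To our knowledge, under the sole assumption \eqref{eq:top} not even a second pair of nontrivial solutions $\pm u$ had been established.

The proof has two parts. First we refine the argument of \cite{bc} to show that, unless $(a)$ holds, some positive solution $w$ has a nontrivial critical group. Then we look for solutions of the form $w$ minus a large number $k$ of bubbles. A bubble behaves like a point charge $q_j>0$ placed at its center $\xi_j$, and the relevant part of the energy is
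$$\sum_jq_jw(\xi_j)+\frac12\sum_jq_j^2H(\xi_j,\xi_j)-\sum_{i<j}q_iq_jG(\xi_i,\xi_j),$$
where $G$ is the Green function and $H$ is its regular part. We do not try to locate a critical point of this function. Instead, we sweep out the domain by curves and put all the charges on one curve at a time. Curves have zero capacity for $N\geq3$, so the resulting min-max level tends to $0$ as $k\to\infty$. A Borsuk--Ulam argument shows that it is positive. The main difficulty is to keep the deformation in a region where the reduction to point charges is valid uniformly in $k$, up to the boundary of the domain. For this we prove a Liouville theorem for systems of charges in hyperbolic space.

Several ideas come from earlier work. The number of bubbles was used as a parameter by Wei and Yan \cite{wy}. Solutions on the sphere made of one positive bubble and a symmetric ring of negative ones are due to del Pino, Musso, Pacard and Pistoia \cite{dmpp}. They were used by Sun, Wei and Yang \cite{swy} for the Brezis--Nirenberg problem in the three-dimensional ball. Chu and Stern \cite{chs} replaced symmetry by a variational argument for a Coulomb energy in their construction of minimal surface doublings. The reduced energy of finitely many bubbles goes back to \cite{bc,r,blr}. The cycle of configurations in Lemma \ref{lem:cycles} is modeled on the one in Gromov's proof of the waist theorem \cite{g,m}.

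The paper is organized in the following way. Section \ref{sec:prelim} collects preliminary material. In Section \ref{sec:euclid} we deduce the results above from two theorems in $\R^N$. The first one is proved in Section \ref{sec:essential}, and the second one in Sections \ref{sec:reduction} to \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Set $p:=2^*-1$, $\nu:=\frac{N-2}{2}$, $\gamma:=\min\{1,p-1\}$ and $f(u):=|u|^{p-1}u$. The stereographic projection from a point outside $\overline{\mathscr{U}}$ transforms \eqref{eq:sphere} into
\begin{equation}\label{eq:P}
-\Delta u=f(u),\qquad u\in H_0^1(\Omega),
\end{equation}
where $\Omega\subset\R^N$ is a bounded smooth domain diffeomorphic to $\mathscr{U}$. Solutions are multiplied by a fixed positive function, and their energy is preserved. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Dirichlet product and norm, $|\cdot|_r$ for the $L^r$-norm, and
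$$J(u):=\frac12\|u\|^2-\frac1{2^*}|u|_{2^*}^{2^*}.$$
The functional $J_+$ is obtained by writing $u^+$ instead of $u$ in the last term. Homology is taken with $\mathbb{Z}_2$-coefficients. The notation $A\lesssim B$ means $A\leq CB$, and $A\approx B$ means $A\lesssim B\lesssim A$.

Let $G(x,y)=\Gamma(x-y)-H(x,y)$ be the Green function of $-\Delta$ in $\Omega$, where $\Gamma$ is the fundamental solution, and write $Gg:=\int_\Omega G(\cdot,y)g(y)\,dy$. Let $h$ be a positive multiple of $G1$ with $|\nabla h|\leq1$. Then $h\leq\operatorname{dist}(\cdot,\partial\Omega)\lesssim h$. It is well known that
\begin{equation}\label{eq:green}
G(x,y)\approx|x-y|^{2-N}\min\Big\{1,\frac{h(x)h(y)}{|x-y|^2}\Big\},\qquad|\nabla_xG(x,y)|\lesssim\frac{G(x,y)}{\min\{|x-y|,h(x)\}},
\end{equation}
that $H(x,y)\approx h(x)^{2-N}$ if $|x-y|\leq h(x)/2$, and that $G(Gg)\lesssim Gg$ for $g\geq0$; see \cite{cz}. In particular, $G(x,y)\gtrsim h(x)h(y)$.

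\begin{lemma}\label{lem:potential}
If $s=G\mu$ with $0\leq\mu\in L^\infty(\Omega)$, then $G(s^p)\lesssim|s|_{2^*}^{p-1}s$ in $\Omega$.
\end{lemma}

\begin{proof}
Fix $x$ and set $g:=G(x,\cdot)$. For $t>0$ the function $s_t:=\min\{s,tg\}\in H_0^1(\Omega)$ is superharmonic, so $\|s_t\|^2\leq\langle s_t,s\rangle=\int s_t\mu\leq ts(x)$. Let $m(t)$ be the integral of $g^{2^*}$ over $\{s>tg\}$. Sobolev's inequality gives
$$t^{2^*}m(t)\lesssim\min\{(ts(x))^{2^*/2},\,|s|_{2^*}^{2^*}\}.$$
Now $G(s^p)(x)=p\int_0^\infty t^{p-1}m(t)\,dt$. Splitting this integral at $t=|s|_{2^*}^2/s(x)$ yields the claim.
\end{proof}

The standard bubbles are
$$U(y):=[N(N-2)]^{\nu/2}(1+|y|^2)^{-\nu},\qquad U_{\xi,\lambda}(x):=\lambda^{-\nu}U\Big(\frac{x-\xi}{\lambda}\Big).$$
Their energy is $\beta:=\frac1N\int U^{2^*}$. We call $q:=\int U_{\xi,\lambda}^p=\lambda^\nu\int U^p$ the \emph{charge} of the bubble, and we use $q$ and $\lambda$ interchangeably as parameters. The kernel of $\Delta+pU^{p-1}$ in $D^{1,2}(\R^N)$ is spanned by $\psi_0:=\nu U+y\cdot\nabla U$ and $\psi_a:=\partial_aU$, $a=1,\dots,N$; see \cite{r}.

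Let $PU_{\xi,\lambda}:=G(U_{\xi,\lambda}^p)$. We denote by $\cN(\ell,\eps)$ the set of functions at distance less than $\eps$ in $H^1_0(\Omega)$ from some sum $\sum_{i=1}^\ell PU_{\xi_i,\lambda_i}$ with
$$\lambda_i<\eps h(\xi_i),\qquad\frac{\lambda_i}{\lambda_j}+\frac{\lambda_j}{\lambda_i}+\frac{|\xi_i-\xi_j|^2}{\lambda_i\lambda_j}>\frac1\eps\quad\text{for }i\neq j.$$
We will use the following known results.

\begin{proposition}\label{prop:known}
\begin{itemize}
\item[$(i)$] Up to a subsequence, a Palais--Smale sequence for $J_+$ converges weakly to a solution $w\geq0$ of \eqref{eq:P}, and its level is $J(w)+\ell\beta$ for some integer $\ell\geq0$. If $\ell=0$, the convergence is strong. If $w=0$ and $\ell\geq1$, the sequence eventually lies in $\cN(\ell,\eps)$ for every $\eps>0$.
\item[$(ii)$] For small $\eps$, each $u\in\cN(\ell,\eps)$ has a best approximation $\sum_{i=1}^\ell\alpha_iPU_{\xi_i,\lambda_i}$ among the sums with $\alpha_i$ near $1$ and parameters as in $\cN(\ell,4\eps)$. Up to permutation, its parameters are unique and depend continuously on $u$.
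\item[$(iii)$] Let $\tau_n\to0^+$ and let $(u_n)$ be a bounded sequence in $H_0^1(\Omega)$ of positive solutions to $-\Delta u_n=u_n^{p-\tau_n}$. Then a subsequence either converges strongly, or converges weakly to $0$ with $\|u_n\|^2\to\ell N\beta$ for some integer $\ell\geq1$.
\end{itemize}
\end{proposition}

For $(i)$ and $(ii)$ see \cite{s,bc}. For $(iii)$ see \cite{blr}. It follows from the facts that blow-up points stay away from the boundary \cite{h} and are isolated and simple \cite{li}.

\section{The result in Euclidean space}\label{sec:euclid}

Let $w_0$ be a positive solution to \eqref{eq:P} and let $E$ be the kernel of $\Delta+f'(w_0)$ in $H_0^1(\Omega)$. Let $X$ be the Banach space of continuous functions with finite norm $\sup|u|/h$. By Hopf's lemma, $w_0\approx h$. The map $w\mapsto Gf(w)=G(h^p(w/h)^p)$ is real analytic from a neighborhood of $w_0$ in $X$ into $C^1(\overline\Omega)$; cf.\ \cite{d}. So the implicit function theorem gives an analytic family $w_z$, for $z$ in a ball $D_\rho:=\{z\in E:|z|<\rho\}$, such that
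$$w_z-w_0-z\in E^\perp,\qquad w_z-Gf(w_z)\in E.$$
The functions $w_z$ are bounded in $C^2(\overline\Omega)$, and $w_z\approx h$. The function $\Phi(z):=J(w_z)$ is analytic and $\nabla\Phi(z)=w_z-Gf(w_z)$.

We call $w_0$ \emph{essential} if $0$ is an isolated critical point of $\Phi$ and, for small $\rho$,
\begin{equation}\label{eq:groups}
H_*(D_\rho,\,D_\rho\cap\{\Phi<\Phi(0)\})\neq0.
\end{equation}
By the local conic structure of semianalytic sets \cite{vdd}, there is a norm-preserving homeomorphism of a small ball which turns $\{\Phi<\Phi(0)\}$ and $\{\Phi=\Phi(0)\}$ into cones. Hence, at an isolated critical point, the groups in \eqref{eq:groups} do not depend on $\rho$ and are the critical groups of $\Phi$ at $0$. By the shifting theorem \cite{ch}, they are the critical groups of $J_+$ at $w_0$, up to a shift of degrees. A nondegenerate solution is essential, since $D_\rho$ is then a point.

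Our results follow from the next two theorems.

\begin{theorem}\label{thm:essential}
Assume that $H_d(\Omega)\neq0$ for some $d\geq1$ and that \eqref{eq:P} has only finitely many positive solutions below each energy level. Then one of them is essential.
\end{theorem}

\begin{theorem}\label{thm:nodal}
Let $\Omega$ be any bounded smooth domain. If \eqref{eq:P} has an essential positive solution $w_0$, then it has sign-changing solutions $u_n$ such that $J(u_n)\to\infty$ and $u_n\to w_0$ in $L^1(\Omega)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
Only part $(ii)$ of the corollary needs an argument. Having a nondegenerate positive solution is an open condition on $\Omega$. Its density follows from \cite{bc} and the transversality argument of Saut and Temam \cite{st}, which we recall. The equation on $(\mathrm{id}+\vartheta)\Omega$, pulled back to $\Omega$, defines a $C^1$ map of $(\vartheta,u)$ which is Fredholm of index $0$ in $u$. At a positive solution $u$, an element $\psi$ of the cokernel of its differential solves the linearized problem and satisfies $\partial_nu\,\partial_n\psi=0$ on the boundary, by Hadamard's formula. Hopf's lemma and unique continuation give $\psi=0$. By the Sard--Smale theorem, all positive solutions are nondegenerate for a dense set of $\vartheta$.
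\end{proof}

\section{The existence of an essential solution}\label{sec:essential}

The test functions and the induction in this section follow \cite{bc}. The new point is to run the induction in the presence of positive solutions.

By Thom's theorem \cite{t} there are a closed connected $d$-manifold $\Sigma$, a continuous map $\iota:\Sigma\to\Omega$ and a class $\mathfrak{o}\in H^d(\Omega)$ such that $\langle\mathfrak{o},\iota_*[\Sigma]\rangle=1$. For $R>2$, let $S_\ell$ be the $\ell$-fold symmetric product of $[0,R]\times\Sigma$. Its elements are unordered tuples $\{(\alpha_i,x_i)\}_{i=1}^\ell$. It is a pseudomanifold whose boundary $\partial S_\ell$ is the set where some $\alpha_i\in\{0,R\}$, and $S_0$ is a point. Define
$$\Psi_\ell:S_\ell\to H_0^1(\Omega),\qquad\Psi_\ell(\{(\alpha_i,x_i)\}):=\sum_{i=1}^\ell\alpha_iPU_{\xi_i,\lambda},\qquad\xi_i:=\iota(x_i).$$

\begin{lemma}\label{lem:test}
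\begin{itemize}
\item[$(i)$] $\max J\circ\Psi_\ell\leq\ell\beta+o(1)$ as $\lambda\to0$. Along any sequence with $\lambda\to0$ and $J\circ\Psi_\ell\to\ell\beta$, we have $\alpha_i\to1$ and $|\xi_i-\xi_j|/\lambda\to\infty$ for $i\neq j$.
\item[$(ii)$] There is $\ell_0$, independent of $R$, such that $\max J\circ\Psi_{\ell_0}<\ell_0\beta$ for small $\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$: Along a subsequence, group the points into clusters of diameter $O(\lambda)$ whose mutual distances are much larger than $\lambda$. The energy converges to the sum, over the clusters, of the energies in $\R^N$ of functions $u=\sum_{i=1}^n\alpha_iU_i$ with $U_i=U(\cdot-y_i)$. If $u\neq0$, set $t_i:=\alpha_iU_i/u$. Then $\|u\|^2=\int u^2\sum_it_iU_i^{p-1}$, so the inequalities of H\"older and Jensen give
$$J(u)\leq\frac1N\Big(\frac{\|u\|^2}{|u|^2_{2^*}}\Big)^{N/2}\leq\frac1N\sum_{i=1}^n\int t_iU_i^{2^*}.$$
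Hence $J(u)<n\beta$, unless $n=1$ and $\alpha_1=1$.

$(ii)$: By $(i)$ it suffices to consider sequences with $\alpha_i\to1$ and $|\xi_i-\xi_j|/\lambda\to\infty$. Write $PU_i:=PU_{\xi_i,\lambda}$, and choose $L$ so that $B(\xi_i,L\lambda)$ carries three quarters of the charge $q$. The standard expansions \cite{bc,r} give
$$J(\alpha_iPU_i)\leq\beta+Cq^2,\qquad\langle PU_i,PU_j\rangle=(1+o(1))q^2G(\xi_i,\xi_j),$$
and $PU_j=(1+o(1))qG(\xi_i,\xi_j)$ in $B(\xi_i,L\lambda)$. The function $(\sum\alpha_iPU_i)^{2^*}-\sum(\alpha_iPU_i)^{2^*}$ is nonnegative, and in that ball it is at least $(2^*-o(1))U_{\xi_i,\lambda}^p\sum_{j\neq i}PU_j$. Therefore
$$J\circ\Psi_\ell\leq\ell\beta+q^2\Big(C\ell-\big(\tfrac14+o(1)\big)\sum_{i\neq j}G(\xi_i,\xi_j)\Big).$$
Since $G$ has a positive lower bound on $\iota(\Sigma)\times\iota(\Sigma)$, any large $\ell_0$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:essential}]
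Let $w_1,\dots,w_n$ be the positive solutions with energy at most $\Lambda:=(\ell_0+1)\beta$. They are isolated. Arguing by contradiction, we assume that all their critical groups vanish. Fix $R$ so large that $J\circ\Psi_\ell<-\beta$ whenever $\ell\leq\ell_0$, some $\alpha_i=R$, and $\lambda$ is small.

\emph{Step 1: We shift the critical levels.} Choose disjoint closed balls in $L^2(\Omega)$ centered at the $w_i$ and not containing $0$. Let $\chi_i\geq0$ be a smooth radial cut-off function on $L^2(\Omega)$, supported in the $i$-th ball and equal to $1$ near $w_i$. For small $\sigma_i>0$ and $\tau\geq0$, set
$$I_\tau(u):=\frac12\|u\|^2-\int_\Omega\Big(\frac{(u^+)^{2^*-\tau}-1}{2^*-\tau}+\frac1{2^*}\Big)+\sum_i\sigma_i\chi_i(u),\qquad I:=I_0.$$
Then $I=J_++\sum\sigma_i\chi_i$. Young's inequality gives $I_\tau\geq I$, and $I_\tau\to I$ uniformly on compact sets.

Palais--Smale sequences for $I_\tau$ at levels at most $\Lambda$ are bounded. If $\tau$ and the $\sigma_i$ are small, their weak limits lie outside the closed shells that support the $\chi_i'$. Indeed, otherwise, letting $\tau,\sigma_i\to0$ and using the compactness of $H_0^1\hookrightarrow L^2$, we would find in one of these shells a nonnegative solution to \eqref{eq:P} with energy at most $\Lambda$. Thus Proposition \ref{prop:known} applies to the Palais--Smale sequences of $I$ and to the critical points of $I_\tau$ at these levels.

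Fix the $\sigma_i$ so that the numbers $0$ and $c_i:=J(w_i)+\sigma_i$ are pairwise distinct modulo $\beta$. In $(0,\Lambda)$, the levels of Palais--Smale sequences for $I$ are of three kinds: $\ell\beta$, $c_i$, and $c_i+\ell\beta$, with $\ell\geq1$. We claim that crossing a level of the last two kinds does not change the homology of the sublevel sets of $I$.

Near $c_i$ the Palais--Smale condition holds and $w_i$ is the only critical point, so this follows from Morse theory. Let $[a,b]$ be a small interval around $c_i+\ell\beta$. For small $\tau>0$, the functional $I_\tau$ satisfies the Palais--Smale condition and, by Proposition \ref{prop:known}$(iii)$, it has no critical value in $[a,b]$. Any relative cycle of $(\{I<b\},\{I<a\})$ has compact support, so it lies in $(\{I_\tau<b\},\{I_\tau<a\})$ for small $\tau$, and it bounds there. Since $I_\tau\geq I$, it bounds in the original pair. The claim is proved.

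\emph{Step 2: The induction.} Set $\cW_\ell:=\{I<(\ell+\frac12)\beta\}$. For small $\lambda$ we have $I\circ\Psi_\ell=J\circ\Psi_\ell$, and $\Psi_\ell$ maps $(S_\ell,\partial S_\ell)$ into $(\cW_\ell,\cW_{\ell-1})$. Let $\zeta_\ell\in H_*(\cW_\ell,\cW_{\ell-1})$ be the image of the fundamental class. It does not depend on $\lambda$. By Step 1, if $1\leq\ell\leq\ell_0$ and $\delta>0$ is small, the inclusions induce isomorphisms
$$H_*(\cW_\ell,\cW_{\ell-1})\cong H_*(\cW_\ell,\cA)\cong H_*(\cB,\cA),\qquad\cA:=\{I<\ell\beta-\delta\},\quad\cB:=\{I<\ell\beta+\delta\}.$$
So $\zeta_{\ell_0}=0$, by Lemma \ref{lem:test}$(ii)$. On the other hand, $\zeta_0$ is the class of the point $0$. It is nonzero, because Sobolev's inequality shows that $I$ reaches the value $\beta$ on every path from $0$ to $\cW_{-1}$. To get a contradiction, we show that $\zeta_\ell=0$ implies $\zeta_{\ell-1}=0$.

Fix $\eps$ so small that Proposition \ref{prop:known}$(ii)$ holds and $\cN:=\cN(\ell,\eps)\subset\cW_\ell$. At levels near $\ell\beta$ we have $\|\nabla I\|\geq c>0$ outside $\cN(\ell,\eps/4)$. Take $\delta<c\eps/8$. In time $\eps/4$, the flow of $-\nabla I/\max\{c,\|\nabla I\|\}$ carries $\cB$ into $\cN\cup\cA$, and during this time it keeps $\cN(\ell,\eps/4)\cup\cA$ inside $\cN\cup\cA$.

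Let $O\subset S_\ell$ be the open manifold where $|\alpha_i-1|<\eps'$ and $|\xi_i-\xi_j|>\lambda/\eps'$, with $\eps'$ so small that $\Psi_\ell(O)\subset\cN(\ell,\eps/4)$. By Lemma \ref{lem:test}$(i)$, for small $\delta$ and $\lambda$ we have $\Psi_\ell(S_\ell)\subset\cB$ and $\Psi_\ell(S_\ell\smallsetminus O)\subset\cA$. So the fundamental class of $O$ along the compact set $\{I\circ\Psi_\ell\geq\ell\beta-\delta\}$ defines a class
$$\zeta\in H_*(\cN,\cN\cap\cA)=H_*(\cN\cup\cA,\cA).$$
If $\zeta_\ell=0$, then the cycle $\Psi_\ell$ bounds in $(\cB,\cA)$. Applying the flow, we get $\zeta=0$.

Marking one of the pairs $(\xi_i,\lambda_i)$ in the best approximation defines an $\ell$-sheeted covering $\pi:\widetilde\cN\to\cN$. Let $\widetilde{\mathfrak{o}}$ be the pullback of $\mathfrak{o}$ by the marked center, and let $\operatorname{tr}$ be the transfer of $\pi$. Then $\pi_*(\widetilde{\mathfrak{o}}\frown\operatorname{tr}\zeta)=0$. Over $O$, this covering is an open subset of $([0,R]\times\Sigma)\times S_{\ell-1}$, on which $\widetilde{\mathfrak{o}}$ is the top class of the factor $\Sigma$. The cap product therefore fixes the marked point at some $x_0\in\Sigma$. We conclude that the map
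$$\Psi':[0,R]\times S_{\ell-1}\to\cW_\ell,\qquad\Psi'(\alpha,y):=\alpha PU_{\iota(x_0),\lambda}+\Psi_{\ell-1}(y),$$
represents $0$ in $H_*(\cW_\ell,\cW_{\ell-1})$.

Take its boundary in $H_*(\cW_{\ell-1},\cW_{\ell-2})$. The face $\alpha=0$ gives $\zeta_{\ell-1}$. The faces where an amplitude equals $R$ are mapped into $\cW_{\ell-2}$. The remaining face, where an amplitude of $y$ vanishes, is parametrized by $[0,R]\times\Sigma\times S_{\ell-2}$. There $\Psi'$ does not depend on the factor $\Sigma$, so this face gives $0$ because $d\geq1$. Hence $\zeta_{\ell-1}=0$.
\end{proof}

\section{A reduction which is uniform in the number of bubbles}\label{sec:reduction}

From now on $w_0$ is an essential solution, $c_0:=J(w_0)$, and $w=w_z$ with $z\in D_\rho$. Unless otherwise stated, constants depend only on $\Omega$ and $w_0$. In particular, they do not depend on the number of bubbles.

\begin{lemma}\label{lem:inverse}
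For $g\in L^\infty(\Omega)$ there are unique $\vp\in E^\perp$ and $e\in E$ such that $-\Delta\vp-f'(w)\vp=g-\Delta e$. They satisfy $|\vp|\lesssim G|g|$ and $|\vp|_1+\|e\|\lesssim\int h|g|$.
\end{lemma}

\begin{proof}
Set $K\vp:=G(f'(w)\vp)$. For small $\rho$, the map $(\vp,e)\mapsto(\vp-K\vp-e,\langle\vp,\cdot\rangle)$ from $X\times E$ to $X\times E^*$ has a uniformly bounded inverse. Choose $n$ such that $K^n:L^1\to X$ is bounded, and set $\vp_0:=\sum_{m<n}K^mGg$. Then $|\vp_0|\lesssim G|g|$. The image of $(\vp-\vp_0,e)$ is $(K^nGg,-\langle\vp_0,\cdot\rangle)$, whose norm is $\lesssim\int h|g|$. Finally, $h\int h|g|\lesssim G|g|$.
\end{proof}

A \emph{configuration} consists of distinct points $\xi_1,\dots,\xi_k\in\Omega$ with charges $q_1,\dots,q_k>0$. We write $\lambda_j$ for the corresponding scales and set
$$h_j:=h(\xi_j),\qquad a_j:=h_j+q_jh_j^{2-N},\qquad r_j:=(q_j/a_j)^{\frac1{N-2}}\leq h_j,$$
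$$P_j:=\sum_{i\neq j}q_iG(\cdot,\xi_i),\qquad V_j:=w+q_jH(\cdot,\xi_j)-P_j.$$
Fix $t_0\in(0,\frac14)$ such that
\begin{equation}\label{eq:t0}
G(x,y)\geq\max\{\tfrac12\Gamma(x-y),\,8H(x,x),\,8H(y,y)\}\qquad\text{if }|x-y|\leq2t_0h(x).
\end{equation}
Fix also $\Theta_0$ with $10w\leq\Theta_0h$, and a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The \emph{size} and the \emph{crowding} of a configuration are
$$\cD:=\sum_j\cD_j,\quad\text{with }\cD_j:=q_ja_j,\qquad\Theta:=\max_j\frac1{h_j}\sum_{i\neq j}q_i\Gamma(\xi_i-\xi_j)\,\chi\Big(\frac{|\xi_i-\xi_j|}{t_0h_j}\Big).$$
We call it \emph{admissible} if $\Theta<5\Theta_0$ and $\cD<\eps_0$, where $\eps_0>0$ is a small constant. Our estimates involve the weight
$$\fb:=h+s,\qquad s:=G\mu,\qquad\mu:=\sum_jq_jh_j^{-N}1_{B(\xi_j,h_j/2)}.$$
By \eqref{eq:green}, $s(x)\approx\sum_jq_jh_jh(x)(h_j+h(x)+|x-\xi_j|)^{-N}$. So $\fb(x)\approx\fb(y)$ if $|x-y|\leq h(x)/2$. Set
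$$b_j:=a_j+s(\xi_j)\approx\fb(\xi_j),\qquad R_j:=(q_j/b_j)^{\frac1{N-2}}\leq r_j,\qquad B_j:=B(\xi_j,\kappa R_j),$$
$$\sigma(x):=\sum_{j:\,x\notin B_j}q_jG(x,\xi_j),\qquad\delta:=\cD^{\frac1{2N}},$$
where $\kappa\in(0,\frac18)$ is the constant in the next lemma.

\begin{lemma}\label{lem:geometry}
Every admissible configuration has the following properties.
\begin{itemize}
\item[$(i)$] $|\xi_i-\xi_j|\geq4\kappa\max\{r_i,r_j\}$ and $q_iq_jG(\xi_i,\xi_j)\lesssim\cD_i+(\cD_i\cD_j)^{1/2}$ for $i\neq j$.
\item[$(ii)$] If the ball $Q_x:=B(x,t_0h(x)/4)$ contains at least two of the points, then their total charge is $\lesssim h(x)^{N-1}$.
\item[$(iii)$] $\sigma\lesssim\fb$ and $b_j\approx a_j+P_j(\xi_j)$.
\item[$(iv)$] $\|s\|^2+|s+\sigma|_1+\sum_jq_jb_j+\sum_jR_j^N\lesssim\cD$. Moreover, $\lambda_j/R_j\approx(q_jb_j)^{\frac1{N-2}}\lesssim\delta^2$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$: If $|\xi_i-\xi_j|\leq t_0\min\{h_i,h_j\}$, then $h_i\approx h_j$ and the bound on $\Theta$ gives $(q_i+q_j)\Gamma(\xi_i-\xi_j)\lesssim h_i$. Otherwise $|\xi_i-\xi_j|\gtrsim\max\{h_i,h_j\}$ and $G(\xi_i,\xi_j)\lesssim(h_ih_j)^{-\nu}$. Both claims follow in each case.

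$(ii)$: Apply the bound on $\Theta$ at two of the points.

$(iii)$: The points outside $Q_x$ contribute $\lesssim s(x)$ to $\sigma(x)$. Among the points in $Q_x$, let $\xi_j$ be the closest to $x$. The others satisfy $|x-\xi_i|\geq\frac12|\xi_i-\xi_j|$, so they contribute $\lesssim h_j$. If $x\notin B_j$, the point $\xi_j$ contributes $\lesssim q_jR_j^{2-N}=b_j$. So $\sigma\lesssim\fb$, and in particular $P_j(\xi_j)\lesssim b_j$. Clearly $b_j\lesssim a_j+P_j(\xi_j)$.

$(iv)$: Cover $\Omega$ by balls $Q_x$ with bounded overlap, and let $m_x$ be the charge in $Q_x$. Hardy's inequality gives $\|s\|^2\lesssim\int h^2\mu^2\lesssim\sum m_x^2h(x)^{2-N}$. By $(ii)$, each term is $\lesssim\sum_{\xi_j\in Q_x}\cD_j$. Next, $\sum q_js(\xi_j)\approx\int\mu s=\|s\|^2$, $|s+\sigma|_1\lesssim\sum q_jh_j$, and $R_j^N=R_j^2q_j/b_j\leq q_jh_j$. The last claim follows from $\lambda_j^{N-2}\approx q_j^2$.
\end{proof}

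Let $U_j:=U_{\xi_j,\lambda_j}$, $d_j(x):=|x-\xi_j|$, and
$$g_j:=\chi(4d_j/h_j)\,U_j^p,\qquad W_j:=Gg_j,\qquad v:=w-\sum_jW_j.$$
The function $g_j$ is radial about $\xi_j$, with integral $q_j'=q_j(1+O(\lambda_j^2/h_j^2))$. Hence $W_j=q_j'G(\cdot,\xi_j)$ outside $B(\xi_j,h_j/2)$, and $W_j=U_j-q_j'H(\cdot,\xi_j)-\Gamma*(U_j^p-g_j)$ everywhere. Writing $G_j:=G(\cdot,\xi_j)$ and $\hat d_j:=\min\{d_j,h_j\}$, we read off that
\begin{equation}\label{eq:W}
\begin{gathered}
|W_j-q_jG_j|\lesssim(\lambda_j/\hat d_j)^2q_jG_j,\\
W_j+|\lambda_j\partial_{\lambda_j}W_j|+\hat d_j|\partial_{\xi_j}W_j|+\min\{d_j,h\}|\nabla W_j|\lesssim q_jG_j.
\end{gathered}
\end{equation}
Moreover, in $B(\xi_j,h_j/2)$, the function $W_j-U_j$ and its derivatives $\lambda_j\partial_{\lambda_j}$, $h_j\partial_{\xi_j}$ and $h_j\nabla$ are $O(a_j)$. Therefore
\begin{equation}\label{eq:v}
|v+U_j|\lesssim b_j\lesssim U_j\ \text{ in }B_j,\qquad|v-w|\lesssim\sigma\lesssim\fb\ \text{ in }\Omega_0:=\Omega\smallsetminus\textstyle\bigcup_jB_j.
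\end{equation}
We measure errors with the functions
$$\Xi:=\sum_j1_{B_j}b_jU_j^{p-1}+s^p+\min\{1,s+\sigma\}^\gamma,\qquad\theta:=\sum_j1_{B_j}\Big(\frac{\lambda_j}{\lambda_j+d_j}\Big)^{1/2}.$$

\begin{lemma}\label{lem:weights}
We have $G\Xi\lesssim(\theta+\delta)\fb$ and
\begin{equation}\label{eq:error}
\Big|f(w)-\sum_jg_j-f(v)\Big|+|f'(v)-f'(w)|\,\fb\lesssim\Xi.
\end{equation}
If $|\vp|\leq\tau(\fb+\sum_jW_j)$ with $\tau\leq1$, then
\begin{equation}\label{eq:holder}
|f'(v+\vp)-f'(v)|\,\fb\lesssim\tau^\gamma(\Xi+1_{\Omega_0}).
\end{equation}
\end{lemma}

\begin{proof}
Since $U_j^{p-1}\lesssim\lambda_j^{1/2}(\lambda_j+d_j)^{-5/2}$, the potential of $1_{B_j}b_jU_j^{p-1}$ is $\lesssim b_j\lambda_j^{1/2}(\lambda_j+d_j)^{-1/2}$. This is $\lesssim(\theta+\delta)\fb$ in $2B_j$, and the balls $2B_j$ are disjoint. The integral of $1_{B_j}b_jU_j^{p-1}$ is $\lesssim b_j\lambda_jR_j^{N-3}\lesssim\delta q_j$, so outside $2B_j$ its potential is $\lesssim\delta q_jG_j$. These terms add up to $O(\delta\sigma)$. By Lemma \ref{lem:potential}, $G(s^p)\lesssim\delta s$. The last term of $\Xi$ has $L^{2N}$-norm $\lesssim\delta$, so its potential is $\lesssim\delta h$.

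The pointwise bounds follow from \eqref{eq:v}, from $g_j\lesssim(q_jG_j)^p$, and from the inequality $|f'(a+b)-f'(a)|\lesssim M^{p-1-\gamma}|b|^\gamma$ for $|a|,|b|\lesssim M$. One takes $M=U_j$ in $B_j$. In $\Omega_0$ one uses that $\fb\lesssim1$ where $s\leq1$, and that $\fb\lesssim s$ elsewhere.
\end{proof}

Set $Z_{ja}(x):=\lambda_j^{-2}\chi(|y|)\psi_a(y)$, where $y=(x-\xi_j)/\lambda_j$ and $a=0,\dots,N$. We impose the conditions
\begin{equation}\label{eq:orth}
\vp\in E^\perp,\qquad\int Z_{ja}\vp=0\quad\text{for all }j,a.
\end{equation}

\begin{proposition}\label{prop:reduction}
Let $\eps_0$ be small. For every $z\in D_\rho$ and every admissible configuration there are $\vp$ satisfying \eqref{eq:orth}, $c_j=(c_{ja})\in\R^{N+1}$ and $e\in E$, such that $u:=v+\vp$ solves
\begin{equation}\label{eq:projected}
-\Delta u-f(u)=\sum_{j,a}c_{ja}Z_{ja}-\Delta\bar e,\qquad\bar e:=\nabla\Phi(z)+e,
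\end{equation}
and
$$|\vp|\lesssim(\theta+\delta)\fb,\qquad|c_j|\lesssim b_j,\qquad|\vp|_1+\|e\|\lesssim\cD.$$
The function $u\in H_0^1(\Omega)$ is $C^1$ in $(z,q,\xi)$ and does not depend on the ordering of the points.
\end{proposition}

\begin{proof}
Set $\|\vp\|_{\fb}:=\sup|\vp|/\fb$ and $|c|_{\fb}:=\max_j|c_j|/b_j$. Consider first the linear problem
$$-\Delta\vp-f'(v)\vp=g+\sum_{j,a}c_{ja}Z_{ja}-\Delta e,$$
subject to \eqref{eq:orth}. Lemmas \ref{lem:inverse} and \ref{lem:weights} give
\begin{equation}\label{eq:pointwise}
|\vp|\lesssim G|g|+(\|\vp\|_{\fb}+|c|_{\fb})(\theta+\delta)\fb.
\end{equation}
We claim that
\begin{equation}\label{eq:linear}
\|\vp\|_{\fb}+|c|_{\fb}\lesssim1\qquad\text{if }|g|\leq\Xi+1.
\end{equation}
If not, there is a sequence of solutions with $\cD\to0$, $|g|\leq o(1)(\Xi+1)$ and $\|\vp\|_{\fb}+|c|_{\fb}=1$. By \eqref{eq:pointwise}, $|\vp|\lesssim(\theta+o(1))\fb$. Choose any index $j$ for each term of the sequence. Up to a subsequence, $b_j^{-1}\vp(\xi_j+\lambda_jy)$ converges locally uniformly to a solution of
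$$-\Delta\bar\vp-pU^{p-1}\bar\vp=\sum_a\bar c_a\chi\psi_a,\qquad|\bar\vp|\lesssim(1+|y|)^{-1/2},\qquad\int\chi\psi_a\bar\vp=0,$$
where $\bar c_a=\lim c_{ja}/b_j$. Testing with $\psi_a$ gives $\bar c_a=0$. Iterating $\bar\vp=\Gamma*(pU^{p-1}\bar\vp)$ shows that $\bar\vp\in D^{1,2}(\R^N)$, so $\bar\vp=0$. As the indices were arbitrary, $|c|_{\fb}\to0$ and $\|\vp\|_{\fb}\to0$. This contradiction proves \eqref{eq:linear}.

By the Fredholm alternative, the linear problem has a unique solution $\vp=Tg\in X$. By \eqref{eq:pointwise} and \eqref{eq:linear}, $|Tg|\lesssim(\theta+\delta)\fb$ if $|g|\leq\Xi+\delta$. Equation \eqref{eq:projected} reads
$$\vp=T\Big(f(v)+\sum_jg_j-f(w)\Big)+T\big(f(v+\vp)-f(v)-f'(v)\vp\big).$$
In $B_j$ we have $\theta b_j\lesssim(\lambda_j/R_j)^{1/2}U_j$. So every $\vp$ with $|\vp|\leq K(\theta+\delta)\fb$ satisfies \eqref{eq:holder} with $\tau\lesssim K\delta$. For such $\vp$, the argument of the second $T$ is $\lesssim K\tau^\gamma(\Xi+\delta)$. Hence, for $K$ large and $\eps_0$ small, the right-hand side maps this set of functions into itself and is a contraction for $\|\cdot\|_{\fb}$.

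By \eqref{eq:holder} and \eqref{eq:linear}, the fixed point is nondegenerate, and it is the only one with $\sup|\vp|/(\fb+\sum_jW_j)<\tau_0$, for some fixed $\tau_0>0$. This is an open condition, so the implicit function theorem gives the $C^1$ dependence in $X$. The equation then gives it in $H_0^1(\Omega)$.

It remains to bound $|\vp|_1+\|e\|$. We have $-\Delta\vp-f'(w)\vp=g-\Delta e$, where
$$g:=f(u)+\sum_jg_j-f(w)-f'(w)\vp+\sum_{j,a}c_{ja}Z_{ja}.$$
In $B_j$, $|g|\lesssim b_jU_j^{p-1}$. In $\Omega_0$, $|g|\lesssim\sigma+s^p+\delta^\gamma|\vp|$. Since $\int hs^p\approx|G(s^p)|_1\lesssim|s|_1$, we obtain $\int h|g|\lesssim\cD+\delta^\gamma|\vp|_1$. Lemma \ref{lem:inverse} completes the proof.
\end{proof}

The reduced energy is the $C^1$ function $F(z,q,\xi):=J(u)-k\beta$. We give tangent vectors the norm $\max_j\max\{|\dot z|,|\dot q_j|/q_j,|\dot\xi_j|/r_j\}$, and we denote the dual norm by $\|\cdot\|_*$. Set
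$$A:=\sum_jq_jw(\xi_j),\qquad Q:=\frac12\sum_jq_j^2H(\xi_j,\xi_j)-\sum_{i<j}q_iq_jG(\xi_i,\xi_j).$$
Note that $\sum_jq_jV_j(\xi_j)=A+2Q$ and $A+|Q|\lesssim\cD$.

\begin{proposition}\label{prop:energy}
The following estimates hold.
\begin{itemize}
\item[$(i)$] $|\partial_{q_j}F-V_j(\xi_j)|+R_j\,|q_j^{-1}\nabla_{\xi_j}F-\nabla V_j(\xi_j)|\lesssim(\delta+|z|)b_j$.
\item[$(ii)$] $|\nabla_zF-\nabla\Phi(z)|\lesssim\cD$.
\item[$(iii)$] $\|J'(u)\|\lesssim\|dF\|_*$.
\item[$(iv)$] $|F-\Phi(z)-A-Q|\lesssim(\delta+|z|)\cD$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\cR:=-\Delta u-f(u)$ and let $\partial$ be a derivative with respect to $\lambda_j$ or $\xi_j$. Differentiating \eqref{eq:orth}, we get
\begin{equation}\label{eq:dF}
\partial F=\int\cR\,\partial u=\sum_ac_{ja}\int Z_{ja}\,\partial u-\sum_{i\neq j}\sum_ac_{ia}\int Z_{ia}\,\partial W_j-\langle\bar e,\partial W_j\rangle.
\end{equation}
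Note that $\int|Z_{ia}|\approx q_i^2$, that $|c_i|q_i^2\lesssim\delta q_i$, and that $\|\bar e\|\lesssim\delta+|z|$.

$(i)$: Take $\partial=\lambda_j\partial_{\lambda_j}=\nu q_j\partial_{q_j}$ and set $Lu:=\nu u+(x-\xi_j)\cdot\nabla u$. By \eqref{eq:W}, the last two terms of \eqref{eq:dF} are $O(\delta q_jP_j(\xi_j))$ and $O(\|\bar e\|q_jh_j)$. Differentiating $\int Z_{ja}\vp=0$ and integrating by parts gives $\int Z_{ja}(\partial+L)\vp=0$. Since $(\partial+L)U_j=0$, we have $(\partial+L)v=O(b_j)$ on the support of $Z_{ja}$. So we may replace $\partial u$ by $-Lu$ in the first sum of \eqref{eq:dF}, with an error $O(\delta q_jb_j)$.

Let $B$ be the ball of radius $\varrho:=\kappa R_j/2$ about $\xi_j$. As $\int_{B_j}|\Delta u|\lesssim q_j$ and $|u|\lesssim b_j$ on $\partial B_j$, we have $\int_B(|u|+R_j|\nabla u|)\lesssim q_jR_j^2$. So the term $\Delta\bar e$ contributes $O(\|\bar e\|q_jR_j^2)$ to $\int_B\cR\,Lu$, and
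$$\nu q_j\partial_{q_j}F=-\int_B\cR\,Lu+O\big((\delta+|z|)q_jb_j\big).$$
The same argument applies to the derivatives in $\xi_j$, with $\nabla u$ in place of $Lu$. Each error gains a factor $R_j^{-1}$, so
$$\nabla_{\xi_j}F=-\int_B\cR\,\nabla u+O\big((\delta+|z|)q_jb_j/R_j\big).$$
The two integrals are given by the Pohozaev identities
\begin{align*}
\int_B\cR\,Lu&=\int_{\partial B}\Big(\frac\varrho2|\nabla u|^2-\varrho(\partial_nu)^2-\nu u\,\partial_nu-\frac{\varrho}{2^*}|u|^{2^*}\Big),\\
\int_B\cR\,\nabla u&=\int_{\partial B}\Big(\frac12|\nabla u|^2n-\partial_nu\,\nabla u-\frac1{2^*}|u|^{2^*}n\Big).
\end{align*}
Let $\widetilde V_j$ be obtained from $V_j$ by replacing $w$ by its first order Taylor polynomial at $\xi_j$. It is harmonic and $O(b_j)$ in $B_j$. Set $u_0:=-q_j\Gamma(\cdot-\xi_j)+\widetilde V_j$. In the annulus $\varrho/2<d_j<2\varrho$ we have $|u-u_0|\lesssim\delta b_j$, by \eqref{eq:W} and Proposition \ref{prop:reduction}, and also $R_j^2|\Delta(u-u_0)|\lesssim R_j^2(b_j^p+1)\lesssim\delta b_j$. Hence $R_j|\nabla(u-u_0)|\lesssim\delta b_j$ on $\partial B$.

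We may therefore replace $u$ by $u_0$ in the boundary integrals and drop $|u|^{2^*}$, with errors $O(\delta q_jb_j)$ and $O(\delta q_jb_j/R_j)$ respectively. For $u_0$ only the terms that are bilinear in $\Gamma$ and $\widetilde V_j$ survive. They give $-\nu q_jV_j(\xi_j)$ and $-q_j\nabla V_j(\xi_j)$.

$(ii)$: Differentiating with respect to $z$ and using \eqref{eq:orth}, we get
\begin{equation}\label{eq:dz}
\nabla_zF=\bar e+O\Big(\sum_j|c_j|q_j^2h_j\Big).
\end{equation}

$(iii)$: Let $M:=\|\bar e\|+\sum_jq_j|c_j|$. By \eqref{eq:projected}, $\|J'(u)\|\lesssim M$. Let $\partial$ run through $\lambda_j\partial_{\lambda_j}$ and the components of $\lambda_j\nabla_{\xi_j}$. The numbers $\int Z_{ja}\partial u=-\int Z_{ja}\partial W_j-\int\vp\,\partial Z_{ja}$ form the matrix $\lambda_j^\nu(\int\chi\psi_a\psi_{a'}+O(\cD))$, whose leading part is invertible. When summed over $j$, the last two terms in \eqref{eq:dF} are $\lesssim\sum_i|c_i|q_i^2P_i(\xi_i)+\cD\|\bar e\|\lesssim\cD M$. Together with \eqref{eq:dz}, this gives $M\lesssim\|dF\|_*+\cD M$.

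$(iv)$: We have $J(u)=\frac1N|u|_{2^*}^{2^*}+\frac12\int\cR u$ and $\int\cR u=J'(w)w+O(\cD)$. Moreover,
\begin{equation}\label{eq:core}
\int_{B_j}|u|^{2^*}=N\beta+O(q_jb_j).
\end{equation}
In $\Omega_0$ we have $|u|\lesssim h+s$, while $|u-w|_1$, $|s|_{2^*}$ and $|\Omega\smallsetminus\Omega_0|$ tend to $0$ with $\cD$. Hence $F(z,tq,\xi)\to\Phi(z)$ as $t\to0$. The configurations $(tq,\xi)$, $0<t\leq1$, are admissible. Integrating $(i)$ along this path gives the claim.
\end{proof}

\section{Balanced configurations}\label{sec:balanced}

We call a nonempty admissible configuration \emph{$\eta$-balanced} if $\cD\leq\eta$ and, with $w=w_0$ in the definition of $V_j$,
$$|V_j(\xi_j)|+r_j|\nabla V_j(\xi_j)|\leq\eta a_j\qquad\text{for all }j.$$

\begin{lemma}\label{lem:extract}
Fix $k$ and a small $\eta>0$. Let $(z_n,q_n,\xi_n)$ be admissible parameters and $m_n\geq0$, with $|z_n|+\delta+m_n\leq\eta$ and $\|dF-m_n\,d\cD\|_*\to0$. Pass to a subsequence along which every $\cD_j$ converges. If the set of points with $\lim\cD_j>0$ is nonempty, it forms an $O(\eta)$-balanced configuration for large $n$.
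\end{lemma}

\begin{proof}
We have $q_j|\partial_{q_j}\cD|+r_j|\nabla_{\xi_j}\cD|\lesssim q_ja_j$. If $\lim\cD_j>0$, Proposition \ref{prop:energy}$(i)$ gives $|V_j(\xi_j)|+R_j|\nabla V_j(\xi_j)|\lesssim\eta b_j$ for large $n$. Since $V_j(\xi_j)=O(a_j)-P_j(\xi_j)$, Lemma \ref{lem:geometry}$(iii)$ yields $b_j\approx a_j$, and so $R_j\approx r_j$. Replacing $w$ by $w_0$ costs $O(\eta h_j)$. If $\cD_i\to0$, then $q_iG(\xi_i,\xi_j)=o(a_j)$ by Lemma \ref{lem:geometry}$(i)$, and the gradient of this term is $o(a_j/r_j)$ by \eqref{eq:green}. So these points can be removed.
\end{proof}

The next result controls the behavior near $\partial\Omega$. Its first part says that, in a balanced configuration, the self-energy of a charge cannot be much larger than its interaction with $w_0$.

\begin{proposition}\label{prop:balanced}
Along any sequence of $\eta$-balanced configurations with $\eta\to0$,
\begin{itemize}
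\item[$(i)$] $\max_jq_j/h_j^{N-1}$ is bounded;
\item[$(ii)$] the number of points tends to infinity.
\end{itemize}
\end{proposition}

\begin{proof}
$(i)$: Assume that the maximum $K$ is attained at $j=1$ and that $K\to\infty$. Then $h_1\to0$, because $K^2h_1^N\leq\cD$. Move the origin to the boundary point closest to $\xi_1$, rotate, divide lengths by $h_1$ and divide charges by $q_1$. The domains converge to $\R^N_+=\{x_N>0\}$, and $\xi_1$ converges to an interior point. In the new variables
$$q_j\leq h_j^{N-1},\qquad\Theta\lesssim K^{-1},\qquad P_1(\xi_1)\lesssim1,$$
and the contribution of $w_0$ to $V_j$ tends to $0$ locally in $C^1$.

By the proof of Lemma \ref{lem:geometry}$(ii)$, a ball $Q_x$ either contains at most one point or has charge $\lesssim K^{-1}h(x)^{N-1}$. So, up to a subsequence, the measures $\sum q_j\delta_{\xi_j}$ converge locally to an atomic measure, for whose atoms we keep the notation $(q_j,\xi_j)$. They are uniformly separated in the hyperbolic metric of $\R^N_+$ and satisfy $q_j\lesssim\xi_{j,N}^{N-1}$. Each atom is the limit of a single point, which has no other point of its configuration in a fixed neighborhood.

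We pass to the limit in the potentials. The points with $|\xi_j|\leq L$ and $h_j\leq t$ satisfy $\sum q_jh_j\lesssim L^{N-1}t$, so their contribution vanishes as $t\to0$. By \eqref{eq:green} and $P_1(\xi_1)\lesssim1$, the points with $|\xi_j|>L$ contribute $\lesssim h(x)$ for $|x|\leq L/2$, uniformly for large $L$. Hence the limit potential is $\sum q_jG_+(\cdot,\xi_j)$ plus a nonnegative harmonic function bounded by $Cx_N$, that is, plus $\alpha x_N$ with $\alpha\geq0$. Here $G_+=\Gamma-H_+$ is the Green function of $\R^N_+$. With $P_j:=\alpha x_N+\sum_{i\neq j}q_iG_+(\cdot,\xi_i)$, the balancing conditions become
\begin{equation}\label{eq:limit}
P_j(x)-q_jH_+(x,\xi_j)=O(|x-\xi_j|^2)\qquad\text{as }x\to\xi_j,\text{ for every }j.
\end{equation}

We show that \eqref{eq:limit} is impossible. Let $\mathsf d$ be the hyperbolic distance. Then $G_+(x,y)=(x_Ny_N)^{-\nu}\mathsf g(\mathsf d(x,y))$, where $\mathsf g(t)$ is a positive multiple of $\sinh(t/2)^{2-N}-\cosh(t/2)^{2-N}$. Thus $\mathsf g'<0$, and $|\mathsf g'|\lesssim\mathsf g$ away from $0$. Set $m_j:=q_j\xi_{j,N}^{-\nu}$ and
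$$\widehat P_j:=x_N^\nu P_j=\alpha x_N^{N/2}+\sum_{i\neq j}m_i\,\mathsf g(\mathsf d(\cdot,\xi_i)).$$
The function $x_N^\nu H_+(x,\xi_j)$ is critical at $\xi_j$. So \eqref{eq:limit} says that $\nabla\widehat P_j(\xi_j)=0$ and that $\widehat P_j(\xi_j)$ is a fixed positive multiple of $m_j$.

Fix $L>|\xi_1|$ and let $\phi$ be the squared hyperbolic distance to the convex set $\{|x|\geq L\}$. This function is $C^1$ and convex along hyperbolic geodesics. In $\{|x|<L\}$ it is strictly convex and $\partial_{x_N}\phi<0$. Using hyperbolic gradients and products, we have
$$0=\sum_jm_j\,\nabla\phi(\xi_j)\cdot\nabla\widehat P_j(\xi_j)=\alpha\sum_jm_j\,(\nabla\phi\cdot\nabla x_N^{N/2})(\xi_j)+\sum_{i<j}m_im_j\,\mathsf g'(\mathsf d(\xi_i,\xi_j))\,\phi_{ij},$$
where $\phi_{ij}\geq0$ is the increment of the derivative of $\phi$ along the unit speed geodesic from $\xi_i$ to $\xi_j$. The rearrangement is allowed, because the sum of the absolute values of all terms is
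$$\lesssim\sum_{|\xi_j|<L}m_j^2|\nabla\phi(\xi_j)|\lesssim\sum_{|\xi_j|<L}\xi_{j,N}^N(1+|\log\xi_{j,N}|)<\infty.$$
All terms on the right-hand side of the identity are nonpositive. Since $\widehat P_1(\xi_1)>0$, either $\alpha>0$ or there is a second atom. In both cases a term involving $\xi_1$ is negative. This is a contradiction.

$(ii)$: Assume that the number of points is fixed. By $(i)$, $a_j\approx h_j$, $P_j(\xi_j)\approx h_j$ and $\cD_j\approx q_jh_j\approx r_j^{N-2}h_j^2$. Let $\cD_1$ be the largest of the $\cD_j$. After passing to a subsequence, let $\mathcal I$ be the set of those $i$ for which $\cD_i/\cD_1$ has a positive limit and $|\xi_i-\xi_1|/r_1$ has a finite limit. For $i\in\mathcal I$ we have $h_i\approx h_1$, hence $q_i\approx q_1$ and $r_i\approx r_1$. This is clear if $r_1/h_1\to0$, and otherwise it follows from $h_i^N\gtrsim\cD_i\approx h_1^N$.

We claim that $q_iG(\xi_i,\xi_j)=o(h_j)$ for $j\in\mathcal I$ and $i\notin\mathcal I$. If $\cD_i/\cD_1\to0$, use $q_jG(\xi_i,\xi_j)\leq P_i(\xi_i)\lesssim h_i$. Otherwise $t:=|\xi_i-\xi_j|$ satisfies $t/r_1\to\infty$. Then the term is $\lesssim q_1t^{2-N}$ if $t\leq h_j/2$, and it is $\lesssim\cD_1h_jt^{-N}$ if $t\geq h_j/2$. Both bounds are $o(h_j)$. By \eqref{eq:green}, the gradient of the term is $o(h_j/r_j)$.

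Thus, dividing lengths by $r_1$ and charges by $q_1$, we obtain in the limit finitely many distinct points $y_j$ with charges $\bar q_j>0$, $j\in\mathcal I$, which satisfy the balancing conditions exactly.

If $r_1/h_1\to0$, these conditions say that $\sum_{i\neq j}\bar q_i\Gamma(\cdot-y_i)$ is positive and critical at $y_j$. So there are at least two points, and criticality fails at an extreme point of their convex hull.

If $r_1\approx h_1$, then $h_1\to0$ and the limit domain is $\R^N_+$. In this case $(\bar q,y)$ is a critical point of $A+Q$, where $A=\alpha\sum\bar q_jy_{j,N}$, with $\alpha>0$ by Hopf's lemma, and $Q$ is formed with $G_+$ and $H_+$. Homogeneity in $\bar q$ gives $A+2Q=0$, and homogeneity in $y$ gives $A+(2-N)Q=0$. Hence $A=0$, which is impossible.
\end{proof}

\section{The proof of the main result}\label{sec:proof}

It remains to prove Theorem \ref{thm:nodal}. We fix $\rho$ and $\eps_0$ small. In particular, $0$ is the only critical point of $\Phi$ in $\overline D_\rho$. For $\eps\in(0,\eps_0/5)$, let
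$$\cK:=\{(z,q,\xi):\ z\in D_\rho,\ \Theta\leq4\Theta_0,\ \cD\leq4\eps,\ F\leq c_0+\eps^2\}.$$
The first lemma will allow us to decrease $F$ without decreasing $\Theta$ or $\cD$, once these quantities are large.

\begin{lemma}\label{lem:barrier}
If $\eps$ is small, the following statements hold for every $k$.
\begin{itemize}
\item[$(i)$] At each point of $\cK$ with $\Theta\geq\Theta_0$ there is an index $i$ such that $\partial_{q_i}F<0$.
\item[$(ii)$] The infimum of $\|dF-m\,d\cD\|_*$, over all $m\geq0$ and all points of $\cK$ with $\cD\geq\eps$, is positive.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$: Set $y_i:=q_iH(\xi_i,\xi_i)$. If $P_i(\xi_i)>2(w(\xi_i)+y_i)$ for some $i$, then $-V_i(\xi_i)\gtrsim b_i$, and Proposition \ref{prop:energy}$(i)$ gives the claim. Assume that there is no such index, and let the maximum defining $\Theta$ be attained at $j$. By \eqref{eq:t0}, $P_j(\xi_j)\geq\frac12\Theta_0h_j$, so $y_j\geq\frac3{20}\Theta_0h_j$. There is $i\neq j$ with $|\xi_i-\xi_j|\leq2t_0h_j$, and \eqref{eq:t0} gives
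$$8y_j\leq2w(\xi_i)+2y_i,\qquad8y_i\leq2w(\xi_j)+2y_j.$$
Adding these inequalities, $6y_j\leq2w(\xi_i)+2w(\xi_j)\leq\frac35\Theta_0h_j$. This is a contradiction.

$(ii)$: Otherwise, for arbitrarily small $\eps$, there are $k$ and a sequence along which this norm tends to $0$. The estimates below hold far enough along such a sequence, and $o(\cdot)$ refers to $\eps\to0$.

As $\cD$ does not depend on $z$, Proposition \ref{prop:energy}$(ii)$ gives $|\nabla\Phi(z)|\lesssim\eps$. So $z=o(1)$, and the \L ojasiewicz gradient inequality \cite{lo} gives $|\Phi(z)-c_0|=o(\eps)$. Then Proposition \ref{prop:energy}$(iv)$ yields $A+Q\leq o(\eps)$. Applying $dF-m\,d\cD$ to the unit vector $\sum_jq_j\partial_{q_j}$, we get $A+2Q\geq m\eps-o(\eps)$. Therefore $A+m\eps\leq o(\eps)$.

In particular, $m=o(1)$. By Lemma \ref{lem:extract}, the configuration contains an $o(1)$-balanced one of size at least $\eps/2$. By Proposition \ref{prop:balanced}$(i)$, this size is $\lesssim A=o(\eps)$, a contradiction.
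\end{proof}

Let $\cC$ be the manifold of unordered sets of $k$ distinct points of $\Omega$.

\begin{lemma}\label{lem:cycles}
Let $k$ be a large power of $2$. There are a continuous function $\varpi:\cC\to(0,C]$, a properly embedded submanifold $Z\subset\cC$ of dimension $k+N-1$, and a smooth map $\Upsilon:M\to\cC$ from a closed manifold of dimension $(N-1)(k-1)$, with the following properties.
\begin{itemize}
\item[$(i)$] $\Upsilon$ meets $Z$ transversally at an odd number of points.
\item[$(ii)$] If $\xi\in\Upsilon(M)$, then $\varpi(\xi)\gtrsim1$, $h_j\gtrsim1$, and $|\xi_i-\xi_j|^{N-2}\gtrsim k^{7/4-N}$ for $i\neq j$.
\item[$(iii)$] If $\xi\in Z$ and $\varpi(\xi)\geq k^{-3/4}$, then $h_j\approx\varpi(\xi)$ for all $j$. If, in addition, all charges are equal and $\Theta\leq4\Theta_0$, then
$$\cD\lesssim\varpi(\xi)^2k^{3-N}\qquad\text{and}\qquad\cD\lesssim1/\log k.$$
\end{itemize}
\end{lemma}

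\begin{proof}
Take the barycentric subdivision of a smooth triangulation of $\overline\Omega$. Let $\pi:\overline\Omega\to\R^{N-1}$ be affine on each simplex, with first component $\pi_1$ equal to $0$ at the boundary vertices and positive at the others. Then $\pi_1\approx h$. For generic values at the vertices, $\pi$ has rank $N-1$ on every $N$-simplex. Let $\bar\pi(\xi)$ be the average of the $\pi(\xi_j)$, and let $\varpi$ be its first component. The tuple $\mathfrak s(\xi):=(\pi(\xi_j)-\bar\pi(\xi))_j$ is a continuous section of the vector bundle over $\cC$ whose fiber consists of the maps from the set $\xi$ to $\R^{N-1}$ with zero sum. This bundle has rank $(N-1)(k-1)$.

Set $\tau:=2^{-1-1/(4N-8)}<\frac12$. Let $M_0$ be a point and $\Upsilon_0:=\{0\}\subset\R^N$. Inductively, let $M_n$ be the quotient of $\mathbb{S}^{N-1}\times M_{n-1}\times M_{n-1}$ by the free involution $(e,y,y')\mapsto(-e,y',y)$, and set
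$$\Upsilon_n(e,y,y'):=\big(e+\tau\Upsilon_{n-1}(y)\big)\cup\big(-e+\tau\Upsilon_{n-1}(y')\big).$$
This is a set of $2^n$ points with barycenter $0$ in the ball of radius $1/(1-\tau)$. Since $\tau/(1-\tau)<1$, their mutual distances are $\gtrsim\tau^n$. For $k=2^n$, let $M:=M_n$. Let $\Upsilon$ be $\Upsilon_n$ followed by a fixed affine chart inside an $N$-simplex, in which $\pi$ is, up to an affine isomorphism, the projection onto the first $N-1$ coordinates. Then $(ii)$ holds.

Split the fiber into the difference of the averages over the two halves and the fibers of the two halves. The section $\mathfrak s\circ\Upsilon_n$ then has three components: the first $N-1$ coordinates of $e$, and multiples of $\mathfrak s\circ\Upsilon_{n-1}(y)$ and $\mathfrak s\circ\Upsilon_{n-1}(y')$. By induction, it has exactly one zero in $M_n$, and this zero is nondegenerate. Choose a smooth section within distance $1/k$ of $\mathfrak s$ which is transverse to zero, and whose pullback to $M$ is also transverse to zero. Let $Z$ be its zero set. The parity of the number of zeros on $M$ does not depend on the section, so $(i)$ holds.

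If $\xi\in Z$, then $|\pi(\xi_j)-\bar\pi(\xi)|\leq1/k$. This gives $h_j\approx\varpi$ when $\varpi\geq k^{-3/4}$. A fixed fraction of the points lie in one simplex, and there they are within $O(1/k)$ of a segment. Order them along this segment. For each $l\leq k^{1/8}$ the distances $|\xi_{i+l}-\xi_i|$ add up to $O(l)$. So at least half of them are $\lesssim l/k$, and thus smaller than $t_0h_i$. If all charges equal $t$, averaging over $i$ gives
$$\Theta\gtrsim\frac t\varpi\,k^{N-2}\sum_{l\leq k^{1/8}}l^{2-N}.$$
If $\Theta\leq4\Theta_0$, it follows that $t\lesssim\varpi k^{2-N}\leq\varpi^{N-1}$. Hence $\cD\approx kt\varpi\lesssim\varpi^2k^{3-N}/\sum_{l\leq k^{1/8}}l^{2-N}$, which gives both bounds in $(iii)$.
\end{proof}

\begin{proposition}\label{prop:minmax}
Let $\eps$ be small. If $k$ is a sufficiently large power of $2$, there are $a>0$ and a sequence in $\cK\cap\{F\geq c_0+a\}$ along which $\|dF\|_*\to0$.
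\end{proposition}

\begin{proof}
We work with unordered configurations. Let $\cT:=\cC\times(0,\infty)$ and $\Pi(z,q,\xi):=(z,\xi,\sum_jq_j)\in D_\rho\times\cT$. Set $q_*:=c_*k^{7/4-N}$, with $c_*>0$ a small constant, and
$$\mathcal S:=\Pi^{-1}\big(\{\Phi\geq c_0\}\times\Upsilon(M)\times\{q_*\}\big).$$
By Lemma \ref{lem:cycles}$(ii)$, on $\mathcal S$ we have $\Theta+P_j(\xi_j)\lesssim c_*$ and $A\approx\cD\approx q_*$. Proposition \ref{prop:energy}$(iv)$ then gives a number $a\approx k^{7/4-N}$ such that, for large $k$,
\begin{equation}\label{eq:link}
\Theta<\Theta_0,\qquad\cD<\eps,\qquad F\geq c_0+3a\qquad\text{on }\mathcal S.
\end{equation}
Arguing by contradiction, assume that $\|dF\|_*$ is bounded away from $0$ on $\cK':=\cK\cap\{F\geq c_0+a\}$.

\emph{Step 1: The deformation.} There are $c_k>0$ and smooth vector fields $Y_0,Y_1,Y_2$ with the following properties on $\cK'$:
\begin{itemize}
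\item $|Y_0|\leq2$ and $dF(Y_0)\leq-c_k$;
\item $Y_1$ is a nonnegative combination of the $\partial_{q_i}$, and $dF(Y_1)\leq-c_k$ where $\Theta\geq\Theta_0$;
\item $|Y_2|\leq2$, and $dF(Y_2)\leq-c_k$, $d\cD(Y_2)\geq0$ where $\cD\geq\eps$.
\end{itemize}
They are obtained by patching pointwise choices with a partition of unity. For $Y_1$ we use Lemma \ref{lem:barrier}$(i)$. For $Y_2$ we use Lemma \ref{lem:barrier}$(ii)$ to separate the ray $\{dF-m\,d\cD:m\geq0\}$ from a ball about $0$, and we add a small multiple of $\sum q_j\partial_{q_j}$ to make $d\cD(Y_2)$ positive. Where $|z|\geq\rho/2$ we make the choices for $Y_0$ and $Y_2$ with the unit vector in the direction of $-\nabla\Phi(z)$. By Proposition \ref{prop:energy}$(ii)$, we then have $dF(Y_0),dF(Y_2)\leq-c_\rho$ there, with $c_\rho>0$ independent of $k$ and $\eps$.

Set
$$Y:=(1-\chi(\Theta/\Theta_0))\,Y_1+\chi(\Theta/\Theta_0)\big[(1-\chi(\cD/\eps))\,Y_2+\chi(\cD/\eps)\,Y_0\big].$$
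Multiply $Y$ by a locally Lipschitz cut-off function which vanishes if $\Theta\geq4\Theta_0$, $\cD\geq4\eps$ or $F\leq c_0+a$, and which equals $1$ outside the set
$$\mathcal X:=\{\Theta\geq3\Theta_0\}\cup\{\cD\geq3\eps\}\cup\{F\leq c_0+2a\}.$$
Let $\eta_t$ be the flow of this field. Along it $F$ does not increase, $\Theta$ does not decrease where $\Theta>2\Theta_0$, and $\cD$ does not decrease where $\cD>2\eps$. So a trajectory that enters $\mathcal X$ stays there.

Consider a trajectory starting in $\cK\cap\{|z|\leq\rho/2\}$. The total decrease of $F$ along it is at most $\eps^2$, and $|\dot z|\leq-2\dot F/c_\rho$ where $|z|\geq\rho/2$. So $|z|\leq3\rho/4$ if $\eps$ is small, and the trajectory stays in $\cK$. Since $\dot q_j\geq-2q_j$ and $|\dot\xi_j|\leq2h_j$, the numbers $q_j$ and $h_j$ stay away from $0$ on bounded time intervals. By Lemma \ref{lem:geometry}$(i)$, so do the distances between the points. Hence the trajectory exists for all $t\geq0$. Outside $\mathcal X$ we have $\dot F\leq-c_k$, so it lies in $\mathcal X$ at time $T:=\eps^2/c_k$.

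\emph{Step 2: The intersection.} Since $w_0$ is essential, there are a relative cycle $\alpha$ and a cohomology class $\alpha^*$ of $(D_\rho,\{\Phi<c_0\})$ with $\langle\alpha^*,\alpha\rangle=1$. By the conic structure, we may take $\alpha$ to be the point $0$ or a cone with vertex $0$. Then it is supported in $\overline D_{\rho/2}\cap\{\Phi\leq c_0\}$, and $\max_{\partial\alpha}\Phi<c_0$. It does not depend on $k$.

Let $Z':=Z\cap\{\varpi>k^{-3/4}\}$. For $z$ in the support of $\alpha$ and $(\xi,t)\in Z'\times(0,\infty)$, consider the point $\mathbf x=(z,(t,\dots,t),\xi)$. If $\Theta(\mathbf x)\leq4\Theta_0$, then Lemma \ref{lem:cycles}$(iii)$ and Proposition \ref{prop:energy}$(iv)$ give
\begin{equation}\label{eq:upper}
F(\mathbf x)\leq\Phi(z)+C\cD,\qquad\cD\lesssim\min\{\varpi^2k^{3-N},\,1/\log k\}.
\end{equation}
So $\mathbf x\in\cK$ for large $k$, and we move it by the flow. The other points $\mathbf x$ are left fixed. This defines a continuous deformation, still denoted by $\eta$. By Step 1 and \eqref{eq:link}, no point $\eta_T(\mathbf x)$ lies in $\mathcal S$.

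By \eqref{eq:upper}, the points with $z\in\partial\alpha$ do not move. Neither do those with $\varpi\leq2k^{-3/4}$, because $k^{3/2-N}=o(a)$. For the points that do move, $t$ is bounded above and away from $0$, and hence the $\xi_j$ stay apart. So there is a compact manifold with boundary $Z''\subset Z'\times(0,\infty)$ whose interior contains all pairs $(\xi,t)$ that move for some $z$, as well as all pairs with $\xi\in\Upsilon(M)$ and $kt=q_*$.

For $0\leq\tau\leq T$, consider the map
$$\alpha\times Z''\times M\to D_\rho\times\cT\times\cT,\qquad(\mathbf x,y)\mapsto\big(\Pi\eta_\tau(\mathbf x),\,(\Upsilon(y),q_*)\big).$$
Let $\Delta$ be the diagonal of $\cT\times\cT$ and $\Delta^*$ its Thom class. Note that $\dim(Z''\times M)=Nk+1=\dim\cT$. For every $\tau$, the boundary of $\alpha\times Z''\times M$ is mapped outside $\{\Phi\geq c_0\}\times\Delta$. So the value of $\alpha^*\times\Delta^*$ on the image of this cycle is well defined and independent of $\tau$. At $\tau=0$ it equals $1$, by Lemma \ref{lem:cycles}$(i)$. Hence, at $\tau=T$, the image meets $\{\Phi\geq c_0\}\times\Delta$. This means that some $\eta_T(\mathbf x)$ lies in $\mathcal S$, a contradiction.
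\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nodal}]
Fix a small $\eps$ and take the sequence given by Proposition \ref{prop:minmax}. Let $u_n$ be the corresponding functions from Proposition \ref{prop:reduction}. By Proposition \ref{prop:energy}$(iii)$, they form a Palais--Smale sequence for $J$. After passing to a subsequence, $u_n$ converges weakly and almost everywhere to a solution $u_\eps$ of \eqref{eq:P}, and $z$ and all the $\cD_j$ converge.

Let $\ell_\eps$ be the number of indices with $\lim\cD_j>0$. If $\ell_\eps=0$, then parts $(ii)$ and $(iv)$ of Proposition \ref{prop:energy} give $z\to0$ and $F\to c_0$, contrary to $F\geq c_0+a$. So $\ell_\eps\geq1$. Since $|\nabla\Phi(\lim z)|\lesssim\eps$, the limit of $z$ tends to $0$ with $\eps$. By Lemma \ref{lem:extract}, the $\ell_\eps$ surviving points form an $\eta_\eps$-balanced configuration for large $n$, where $\eta_\eps\to0$ as $\eps\to0$.

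Proposition \ref{prop:balanced}$(ii)$ shows that $\ell_\eps\to\infty$ as $\eps\to0$. By Proposition \ref{prop:balanced}$(i)$, for small $\eps$ the surviving points satisfy $h_j^N\gtrsim\cD_j$. So we may assume that they converge to interior points, with positive limit charges. On their balls $B_j$ the functions $u_n$ are uniformly bounded. Therefore \eqref{eq:core} and the bound $|u_n+U_j|\lesssim b_j$ pass to the limit. It follows that $u_\eps$ is negative at the centers of these balls, and that
$$J(u_\eps)=\frac1N|u_\eps|_{2^*}^{2^*}\geq\ell_\eps\beta-C\eps\to\infty\qquad\text{as }\eps\to0.$$
Finally, $|u_n-w_z|_1\lesssim\cD\leq4\eps$. Hence $u_\eps\to w_0$ in $L^1(\Omega)$. In particular, $u_\eps$ changes sign for small $\eps$.
\end{proof}

\end{document}
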